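\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\cC{{\mathcal C}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand{\Oo}{\Omega}
\newcommand{\ve}{\varepsilon}
\newcommand{\abs}[1]{\lvert{#1}\rvert}

\title[Almost Every Piecewise Increasing Map is Hyperbolic]{Almost Every Piecewise Smooth Increasing Interval Map is Hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37E05; Secondary: 37C20, 37C40, 37E10}
\keywords{Discontinuous interval map, hyperbolicity, physical measure, Palis conjecture, closing lemma}

\begin{document}

\begin{abstract}
We study interval maps with finitely many discontinuities and increasing $\cC^3$ branches without critical points. Neither expansion nor contraction is assumed. For every choice of branches, and almost every vertical translation and position of the discontinuities, the map is uniformly expanding outside the basins of finitely many sinks and irrational rotations. It therefore has finitely many physical measures, whose basins cover almost every point. For prevalent branches the rotations are absent. This proves the finiteness conjecture of Palis, in its probabilistic form, for this class of maps.
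\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The statistical theory of piecewise smooth interval maps rests on the quasi-compactness of the transfer operator. This goes back to Lasota and Yorke \cite{LY} and Hofbauer and Keller \cite{HK}. The assumptions on the regularity of the map and on the number of branches were weakened by Keller \cite{Ke} and Butterley \cite{Bu}, among others. All these results assume that some iterate of the map is uniformly expanding. A map which stretches in some places and contracts in others need not satisfy this, even if it has no sink. One would like to know how often the assumption fails. The answer suggested by the conjecture of Palis \cite{Pa} is that, with probability one, there are finitely many physical measures and they describe almost every orbit.

For \emph{continuous} piecewise smooth maps with nonvanishing derivative, Homburg \cite{Ho} extended a theorem of Ma\~n\'e \cite{Ma}. He proved expansion away from the sinks when the periodic orbits are hyperbolic and the map is not infinitely renormalisable. Discontinuities allow much else, such as Cherry attractors, generalised interval exchanges and interval translation maps of infinite type. Brand\~ao, Palis and Pinheiro \cite{BPP} proved that piecewise $\cC^2$ maps have finitely many non-periodic metric attractors, but this gives neither expansion nor physical measures. If every branch is a contraction then the map is asymptotically periodic for almost every position of the discontinuities, by Nogueira, Pires and Rosales \cite{NPR} (see also \cite{GP}). If every branch is a translation the question is the conjecture of Boshernitzan and Kornfeld \cite{BK}. This was proved for three branches by Volk \cite{Vo}, and in a topological form by Drach, Staresinic and van Strien \cite{DSS}.

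Here we answer the question for arbitrary nonlinear increasing branches and any number of discontinuities. The proof works at a density point of the set of bad parameters. It shows that a definite proportion of the nearby parameters cannot be bad.

\section{Piecewise Increasing Maps}\label{sec:maps}

Fix $d\geq2$ and $\cC^3$ functions $f_1,\dots,f_d$ on $[0,1]$ with positive derivative. We extend them to diffeomorphisms of $\bR$ which are affine near infinity. A \emph{parameter} is a vector $p=(\tau,c_1,\dots,c_{d-1})$ with $0=c_0<c_1<\dots<c_d=1$, such that $f_i+\tau$ maps $\Oo_i:=[c_{i-1},c_i]$ into $(0,1)$ for each $i$. The parameters form an open subset of $\bR^d$. The points $c_1,\dots,c_{d-1}$ are the \emph{cuts}, and the map is
\[
F(x)=F_p(x):=f_i(x)+\tau\quad\text{for }x\in[c_{i-1},c_i).
\]
For a word $w=w_0\dots w_{n-1}$ let $f_w:=(f_{w_{n-1}}+\tau)\circ\dots\circ(f_{w_0}+\tau)$. A \emph{sink} is a periodic orbit which avoids the cuts and has multiplier less than $1$. The Lyapunov exponent of an invariant probability measure is $\chi(\mu):=\int\log F'\,d\mu$.

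Let $U=[c_i,f_w(c_i))$ be nonempty, where $w$ begins with the letter $i$. We call $U$ a \emph{rotation interval} if, for some step function $R\geq 1$, the map $F^R$ is a homeomorphism of the circle obtained by joining the ends of $U$, with irrational rotation number. By Denjoy's theory $F^R$ is conjugate to a rotation. All points of $U$ are then generic for one $F$-invariant measure, whose exponent is zero. We call this measure \emph{rotational}.

\begin{main}
For every choice of $f_1,\dots,f_d$ and Lebesgue almost every parameter, the following hold.
\begin{enumerate}
\item There are finitely many sinks and rotational measures.
\item There is $N$ such that $(F^N)'(x)\geq3$ for every $x$ whose orbit neither converges to a sink nor enters a rotation interval.
\item There are finitely many physical measures and their basins cover almost every point. Each is carried by a sink, or is rotational, or has a density of bounded variation and is exponentially mixing up to a period for observables of bounded variation.
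\end{enumerate}
\end{main}

We say that $F$ is \emph{hyperbolic} if these conclusions hold and there is no rotational measure.

\begin{corollary}\label{cor:prev}
Let $3\leq r\leq\infty$. Among maps with $d$ increasing $\cC^r$ branches without critical points, the hyperbolic maps are prevalent in the sense of \cite{HSY}.
\end{corollary}

Some comments are in order. Rotations cannot be dropped from the Main Theorem, since families of circle diffeomorphisms can be written in the above form and have irrational rotation number on a set of positive measure \cite{He}. For almost every parameter with no sink or rotation, an iterate of $F$ is expanding, and so the spectral results of \cite{Bu,Ke} apply. If the branches are translations then (2) says that every orbit enters a rotation interval, which is the behaviour predicted in \cite{BK}. We use in an essential way that the branches are increasing. We make no claim about decreasing branches, critical points or unbounded derivative.

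Both results are deduced in Section~\ref{sec:proof} from the following statement, whose proof occupies Sections~\ref{sec:basic}--\ref{sec:jumps}.

\begin{proposition}\label{prop:key}
For almost every parameter, every non-atomic ergodic measure with $\chi\leq0$ is rotational.
\end{proposition}

In Section~\ref{sec:closing} a non-expanding orbit is closed up to give an almost periodic interval. Section~\ref{sec:contraction} shows that its return map is almost the identity, since otherwise sinks would be too likely. In Section~\ref{sec:circles} a slow drift across this interval turns the dynamics into a composition of circle maps, each with one jump. Section~\ref{sec:jumps} shows that the jumps vanish. We borrow the idea of shortening an orbit before closing it from Pugh \cite{Pu}, and the passage maps between fundamental domains from the theory of saddle-node bifurcations \cite{NPT}. For the Koebe principle and Denjoy's estimates we refer to \cite[Chapters I and IV]{MS}.

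\section{Basic Properties of Typical Parameters}\label{sec:basic}

The \emph{iterates} of an interval $J_0$ along $w$ are $J_j:=f_{w_0\dots w_{j-1}}(J_0)$. We say that $J_j$ has the letter $w_j$, and that it is \emph{admissible} if $J_j\subset\Oo_{w_j}$. A word is \emph{primitive} if it is not a power of a shorter word. By $(1+\eta)J$ we mean the concentric enlargement of $J$.

\begin{lemma}\label{lem:dist}
Suppose $\sum_{j<n}\abs{J_j}\leq M$. Write the map $J_0\to J_j$ in affine coordinates as $h_j:[-1,1]\to[-1,1]$. There are $\theta,C>0$, depending on $M$, such that on $[-1-\theta,1+\theta]$:
\begin{enumerate}
\item $\log h_j'$ and $h_j''$ are bounded by $C$, and the Schwarzian derivative of $h_j$ is bounded by $C\max_{i<n}\abs{J_i}$;
\item if $\tau$ is increased by $t/\sum_{j=1}^n\abs{J_j}^{-1}$, with $\abs t\leq\theta$, then $h_j$ changes by $O(t)$ in $\cC^2$, $\partial_th_j\geq0$ and $\partial_th_n\asymp1$.
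\end{enumerate}
As $M\to0$ the unperturbed $h_j$ tend to the identity in $\cC^2$ on bounded sets.
\end{lemma}

\begin{proof}
Let $g_j:J_0\to J_j$ be the unscaled map. By the chain rule its nonlinearity $g_j''/g_j'$ is $O(\sum_{i<j}g_i')$, its Schwarzian derivative is $O(\sum_{i<j}(g_i')^2)$, and $\partial_\tau g_j=g_j'\sum_{1\leq i\leq j}1/g_i'$. These give the estimates as long as the earlier iterates stay in the intervals $2J_i$. For small $\theta$ they do so by induction.
\end{proof}

In particular limits of the $h_j$, as the lengths tend to zero, are M\"obius maps.

\begin{lemma}\label{lem:generic}
For almost every parameter no $f_w$ has a fixed point of multiplier $1$ or maps a cut to a cut. For every parameter and every $\lambda<1$ there are finitely many sinks with multiplier at most $\lambda$.
\end{lemma}

\begin{proof}
Since $\partial_\tau f_w\geq1$, the equation $f_w(c_i)=c_j$ has at most one solution $\tau$. Likewise $f_w(x)=x$ defines $\tau$ as a $\cC^1$ function of $x$, whose critical points are the fixed points of multiplier $1$. Sard's theorem gives the first statement.

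The components of the immediate basins of the sinks are disjoint, so only finitely many have some $c_i$ as an endpoint. For any other sink the return map fixes both ends of a component, with multipliers at least $1$. A M\"obius map with this property is the identity. By Lemma~\ref{lem:dist}, if the multiplier of the sink is at most $\lambda$, then one of its components has length bounded below in terms of $\lambda$.
\end{proof}

\emph{Until the end of Section~\ref{sec:jumps} we suppose that Proposition~\ref{prop:key} is false.} Then there are $S\subset\{1,\dots,d-1\}$ and a set $E$ of parameters of positive measure\footnote{The parameters having the first property form the projection of a Borel set of pairs $(p,\mu)$, and so a Lebesgue measurable set.} with the following properties.
\begin{itemize}
\item Each $p\in E$ has a non-atomic, ergodic, non-rotational measure $\mu$ with $\chi(\mu)\leq0$, whose support contains $c_i$ if and only if $i\in S$.
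\item The first statement of Lemma~\ref{lem:generic} holds on $E$.
\item For each $\lambda<1$, the sinks with multiplier at most $\lambda$ have periods bounded uniformly on $E$.
\end{itemize}

By the density theorem on lines and Egorov's theorem there are sets $E=E_0\supset E_1\supset\cdots$, whose intersection has positive measure, such that $E_j$ has density one in each coordinate direction uniformly at the points of $E_{j+1}$. Fix $p_0\in\bigcap_jE_j$. A sequence of parameters converging to $p_0$ is \emph{typical} if it lies eventually in every $E_j$.

Suppose that through each term of a typical sequence we are given a segment parallel to a coordinate axis, with lengths tending to zero. Suppose that in each segment we are given a subset whose relative measure is bounded below. Then these subsets eventually meet every $E_j$, and so they contain another typical sequence. We call the passage to it a \emph{move}. Moves can be made one after another. If moves achieve some property with error $\ve$, for each fixed $\ve>0$, then a diagonal sequence is typical and has the property with error $o(1)$.

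We suppress the index of the sequence and pass to subsequences freely. The symbols $o(1)$ and $\asymp$ refer to the sequence, and \emph{definite} means bounded below along it.

A \emph{state} is a pair $(x,i)$ with $x\in\Oo_i$, and an \emph{orbit} is a sequence of states $(x_j,w_j)$ with $x_{j+1}=f_{w_j}(x_j)+\tau$. Call a compact set of states \emph{non-expanding} if the orbits in it carry a shift-invariant measure with $\chi\leq0$. At $p_0$, Zorn's lemma gives a minimal non-expanding set $X$ lying over the support of $\mu$. It contains no periodic orbit of multiplier at most $1$, since the basin of a sink is open and $\mu$ is non-atomic. All intervals used below have length $o(1)$ and lie, with their letters, within $o(1)$ of $X$. So they approach only cuts in $S$.

\begin{lemma}\label{lem:nosink}
Along a typical sequence there is no sink within $o(1)$ of $X$ with multiplier bounded away from $1$.

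Moreover, suppose that the iterates of $J$ along a primitive word $w$ are admissible and have bounded total length. Suppose that $f_w$, rescaled so that $J=[-1,1]$, converges to a M\"obius map $\phi$. Then $\phi$ has no fixed point in $[-1,1]$ with multiplier less than $1$. If it has one in $(-1,1)$ with multiplier $1$ then $\phi$ is the identity.
\end{lemma}

\begin{proof}
Such sinks would have bounded period, and so converge to an attracting orbit in $X$. This also excludes an attracting fixed point of $\phi$ in the interior. One at an endpoint is pushed into the interior, with its whole orbit, by a small fixed $t$ of the right sign in Lemma~\ref{lem:dist}. Finally let $\phi$ be parabolic. At small distance $s$ from its fixed point there is $y$ with $\phi(y)-y=O(s^2)$ and $1-\phi'(y)\asymp s$. Some $t=O(s^2)$ makes $y$ an attracting fixed point. In both cases the sink persists for a definite interval of $t$, so it is reached by a move.
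\end{proof}

\section{Closing an Orbit}\label{sec:closing}

We work first at $p_0$. A \emph{string} is a sequence of iterates $J_0,J_1,\dots$ of a closed interval in which each $J_j$, except possibly the last, contains a point $x$ with $(x,w_j)\in X$. The iterates need not be admissible. Given $\eta>0$, an \emph{inclusion} is a pair $k<l$ with $J_l\subset(1+\eta)J_k$.

An infinite string with $\abs{J_j}\to0$ accumulates at every point of $X$. Indeed the limits of its empirical measures have $\chi\leq0$, and $X$ is minimal. Hence every infinite string with bounded lengths has an inclusion: either this remark applies, or two of its intervals almost coincide. Applying this with $\eta/2$ and using compactness, we obtain for all $s,\delta>0$:
\begin{equation}\label{eq:rec}
\text{a long enough string with $\abs{J_0}\geq s$ and lengths at most $\delta$ has an inclusion.}
\end{equation}

\begin{lemma}\label{lem:string}
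For all $\eta,\delta>0$ there are a string $J_0,\dots,J_m$ along a word $w$, with lengths at most $\delta$, and $y\in J_0$ such that:
\begin{enumerate}
\item $\abs{f_w(y)-y}\leq\eta\abs{J_0}$ and $f_w'(y)\leq1+\eta$;
\item none of $J_0,\dots,J_{m-1}$ contains another, there is no inclusion among them, and their letters are non-decreasing from left to right;
\item the first $m$ iterates of any point of $J_0$ are distinct and are ordered as the $J_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a string \emph{one-sided} if its left endpoints, or its right endpoints, form an orbit in $X$. We first show that for each $\delta$ some one-sided string with lengths at most $\delta$ has an inclusion. Suppose not. Take an orbit $x_0,\dots,x_n$ in $X$ and pull back $[x_n-\delta',x_n]$ and $[x_n,x_n+\delta']$ along it. By \eqref{eq:rec}, if $\delta'$ is small, the lengths stay below $\delta$ and the initial lengths tend to zero uniformly as $n\to\infty$. A string without inclusions has $O(1/s)$ intervals of length in $[s,2s]$, so the sum of the squared lengths is bounded. By the Koebe principle the derivative along the orbit tends uniformly to infinity. This is impossible, as $X$ is non-expanding.

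So take a one-sided string $K_0,\dots,K_n$, with lengths much smaller than $\delta$, whose only inclusion is $(0,n)$. Say that its left endpoints form an orbit. We build a new string backwards, starting with $J=K_n$ and $l=n$. While $l>0$, pull $J$ back by the letter of $K_{l-1}$. Call $K_{l-1}$ the \emph{base} of the new $J$, which contains it. Then replace $l$ by the least index with $K_l\subset J$. We stop when $l=0$, or just before the length exceeds $\delta$. The new string has an inclusion, in the first case because $J\supset K_0$ and in the second by \eqref{eq:rec}.

Any inclusion gives a point as in (1). Indeed, rescale $J_k$ to $[0,1]$ and let $g$ be the map onto $J_l$. Then $g(y)-y-\eta(y-\frac12)$ is non-negative at $0$ and non-positive at $1$, so it has a zero with non-positive derivative. Let $J_0,\dots,J_m$ be a shortest substring satisfying (1), and let $k<l<m$. Then $(k,l)$ is not an inclusion. Let $[x,b]$ and $[x',b']$ be the bases of $J_k$ and $J_l$. By construction $[x,b]\not\subset J_l$ and $[x',b']\not\subset[x,b]$. In particular $J_k\not\subset J_l$. If $J_k$ is to the left of $J_l$, the first relation gives $x<\min J_l\leq x'$. If it is to the right, the first gives $b>\max J_l\geq b'$, and then the second gives $x>x'$. This proves (2).

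Finally, $g-\mathrm{id}$ has the same sign at both ends of $J_k$. If it vanished then $g$ would have a fixed point with $g'\leq1$, contrary to minimality. This proves (3).
\end{proof}

If no interval of a family contains another then their left endpoints and their right endpoints come in the same order. By summing the distances between consecutive endpoints we see that, if the total length is at least $M$, then
\begin{equation}\label{eq:pack}
\text{two of them have endpoints differing by $O(1/M)$ times their length.}
\end{equation}
In particular $\sum_j\abs{J_j}=O(1/\eta)$ in Lemma~\ref{lem:string}.

\begin{lemma}\label{lem:orbit}
For small $\ve>0$ there is $C$ such that, for arbitrarily small $\delta$, the following exist after possibly reflecting the interval. There are a value $\tau^*$, distinct points $z_j$ with $z_{j+1}=f_{w_j}(z_j)+\tau^*$ for $j\in\bZ/n\bZ$, and numbers $0<r_j\leq C\delta$, such that:
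\begin{enumerate}
\item if $z_k<z_l$ then $w_k\leq w_l$ and $z_l-z_k\geq r_k/C-Cr_l$;
\item for $t\leq n$ the derivative from $z_j$ to $z_{j+t}$ is at most $e^{100\ve}r_{j+t}/r_j$;
\item $(z_j,w_j)$ is within $Cr_j$ of $X$, $\sum r_j\leq C$ and $\abs{\tau^*-\tau}\sum r_j^{-1}\leq C$;
\item for each $\kappa>0$, the number of $j$ with $\kappa\leq r_j/r_k\leq1/\kappa$ and $\abs{z_j-z_k}\leq r_k$ is bounded independently of $k$ and $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: small nonlinearity.} Take $M\gg1/\ve$, then $\eta\ll\ve e^{-M}$, and apply Lemma~\ref{lem:string} with $\delta\to0$. Let $g_j:J_0\to J_j$ be the iterates. We claim that, after passing to a substring, there are $y\in J_0$ and $0<\rho\leq\ve\abs{J_0}$ with
\begin{equation}\label{eq:koebe}
\abs{g_m(y)-y}\leq\rho,\qquad g_m'(y)\leq e^\ve,\qquad \abs{g_j''/g_j'}\leq\ve/\rho\ \text{ on }B(y,10\rho).
\end{equation}
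Let $e^{T_j}$ be the derivative of the rescaled $g_j$ at the left endpoint, so that $T_{j+1}-T_j=O(\abs{J_j})$. The maps are almost M\"obius. So the derivative at the right endpoint is $e^{-T_j+o(1)}$, and the rescaled map $J_k\to J_j$ has nonlinearity $O(1+e^{T_j-T_k})$ at the left endpoint.

If the oscillation of $T$ is at most $M$, all rescaled nonlinearities are $O(e^M)$. We keep $y$ and take $\rho=\eta\abs{J_0}$. Otherwise, by symmetry, $T_s-T_t>M$ for some $s<t$. Consider the $k\in[s,t)$ such that $T_k\geq T_j$ for all $j\in[k,t]$. The function $\max_{k\leq j\leq t}T_j$ drops only at these $k$, so their intervals have total length at least a constant times $M$. Choose two of them by \eqref{eq:pack} and take the substring between them. Let $y$ be the left endpoint of its first interval, and $\rho$ a suitable constant times $\abs{J_0}/M$. The rescaled nonlinearities at $y$ are $O(1)$. In both cases the bound extends to $B(y,10\rho)$, because the nonlinearity $N$ of a map $g$ satisfies $N'=Sg+N^2/2$. This proves \eqref{eq:koebe}. We may suppose that $y$ is in the left half of $J_0$.

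\emph{Step 2: closing.} Let $D_j:=g_j'(y)$. We deform the orbit segment $x_j=g_j(y)$, keeping its last point fixed and moving its first point towards it at unit speed. We adjust $\tau$ so that it remains an orbit segment of the word. If $Q_j$ is the current derivative from the first point to $x_j$, then
\begin{equation}\label{eq:speed}
\abs{\dot\tau}=\Big(\sum_{j\geq1}Q_j^{-1}\Big)^{-1},\qquad\abs{\dot x_j}\leq Q_j.
\end{equation}
Parts of the segment will be erased. Each remaining point therefore has an arrival index $a$ and a departure index $b$ in the original numbering. Initially $a=b$.

When points collide, choose a colliding pair $x_k=x_l$, $k<l$, with $l-k$ least. If $D_{a(l)}\leq e^{20\ve}D_{b(k)}$ we stop, and $x_k,\dots,x_{l-1}$ is the periodic orbit. Otherwise we erase the loop, give the merged point the indices $a(k)$ and $b(l)$, and go on. Thus each point has $a=b$ or $D_b\geq e^{20\ve}D_a$. Since $D_m\leq e^\ve$, a collision of the first and last points stops the process. So it lasts for time at most $\rho$.

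To control the process give each point $x$ the two coordinates $g_a^{-1}(x)$ and $g_b^{-1}(x)$. Suppose that all coordinates lie in $B(y,10\rho)$, where $g_j'=e^{\pm10\ve}D_j$. The change from the first coordinate to the second has derivative at most $1$. The step to the next point displaces the coordinate by some $\Delta\leq2\abs{\Delta\tau}/D_a$, where $a$ is the arrival index of that point. By \eqref{eq:koebe} it has derivative at most $e^{\ve\Delta/\rho}$. Suppose also that $\sum\Delta\leq10\rho$. Then $Q_j\leq3D_{a(j)}$, and \eqref{eq:speed} shows that every coordinate has speed at most $2$. The set of arrival indices only decreases, so \eqref{eq:speed} also gives $\abs{\Delta\tau}\sum_{j\geq 1} D_{a(j)}^{-1}\leq3\rho$. Hence the coordinates stay in $B(y,2\rho)$ and $\sum\Delta\leq6\rho$, and both suppositions persist to the end.

Put $r_j:=D_{b(j)}\abs{J_0}$, which is comparable to $\abs{J_{b(j)}}$ with constants depending on $\ve$. The above estimates and the stopping rule give (2) and (3), and (4) holds because there are no inclusions. Surviving points never cross, so they are ordered as the intervals $J_{b(j)}$. The distance from $z_j$ to the right endpoint of its interval is comparable to $r_j$, and these endpoints come in the same order. This gives (1).
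\end{proof}

An \emph{arc} is a sequence of iterates $I_0,\dots,I_n$, $n\geq1$, of which all but the last are admissible. A \emph{chain} is a cyclic list of at most $d$ arcs, of total length $o(1)$, such that $I_n\subset(1+o(1))I_0'$ for each arc. Here and below a prime refers to the next arc.

\begin{lemma}\label{lem:chain}
Some typical sequence has a chain.
\end{lemma}

\begin{proof}
It suffices to obtain errors $O(\ve)$ for each fixed $\ve$. Apply Lemma~\ref{lem:orbit} with $\delta\to0$, and fix $\kappa\ll\ve/C^2$ and then $\theta\ll\kappa$. We will move the cuts, and call $j$ \emph{bad} at a cut if $[z_j,z_j+2\theta r_j]$ then fails to lie on the side prescribed by its letter.

Fix a cut $c_i$. Call $j$ \emph{left} if $w_j\leq i$ and \emph{right} otherwise. If the leftmost right point is below $c_i$, let $a$ be its index. If not, let $a$ be the index of the rightmost left point, provided that $z_a>c_i-r_a$. If there is no such $a$ we leave the cut alone, and by Lemma~\ref{lem:orbit}(1) nothing is bad there. Otherwise $\abs{z_a-c_i}\leq Cr_a$. Let
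\[
Q:=\{j:\abs{z_j-z_a}\leq10C^2\theta r_a\},
\]
and let $b\in Q$ maximise $r_b$. By Lemma~\ref{lem:orbit}(4) we can choose $\theta$ so small that
\begin{equation}\label{eq:annulus}
z_j=z_a+o(r_a)\quad\text{for all $j\in Q$ with }\kappa\leq r_j/r_a\leq1/\kappa.
\end{equation}
We move $c_i$ so that $b$ is not bad, and every bad $j$ lies in $Q$ and has $\abs{z_j-z_b}\leq\ve\theta r_b$.

If $b$ is right, move $c_i$ into $(z_b-\kappa\theta r_a,z_b)$. A bad right point lies between $z_a$ and $z_b$. A bad left point has $0\leq z_a-z_j\leq2\theta r_j+\kappa\theta r_a$, so $r_j\leq4C^2r_a$ by Lemma~\ref{lem:orbit}(1). Hence all bad points are in $Q$. The bound on $\abs{z_j-z_b}$ is immediate if $r_b>r_a/\kappa$. Otherwise it follows from \eqref{eq:annulus}, since bad left points with $r_j<\kappa r_a$ are within $3\kappa\theta r_a$ of $z_a$.

If $b$ is left then $r_b\leq2C^2r_a$, so $z_b=z_a+o(r_a)$. Move $c_i$ into $(z_b+3\theta r_b,z_b+4\theta r_b)$. As before all bad points are in $Q$, and so none is left. A bad right point has $r_j\geq r_b/(2C^2)$ by Lemma~\ref{lem:orbit}(1), and \eqref{eq:annulus} applies.

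Finally move $\tau$ into $[\tau^*,\tau^*+\kappa\theta/\sum r_j^{-1}]$. For each index $b$ chosen above (or for any one index, if none was chosen) follow $I^b:=[z_b,z_b+\theta r_b]$ along the word. For one period its iterates lie in the intervals $[z_j,z_j+(1+O(\ve))\theta r_j]$. Stop at the first bad index, or after one period. The result is an arc which ends in $(1+O(\ve))I^{b'}$ for one of the chosen indices $b'$. Some of these arcs form a cycle, and their total length is $O(C\theta)$.
\end{proof}

\section{Excluding Contraction}\label{sec:contraction}

A chain is \emph{strong} if in each arc an endpoint $x_0$ of $I_0$ is marked, with iterates $x_j$, and
\begin{equation}\label{eq:strong}
\abs{x_n-x_0'}+\abs{I_n}=o(\abs{I_0'}).
\end{equation}
One expects a sink near the marked orbit. The difficulty is that this orbit may pass near the cuts at unboundedly many scales.

\begin{lemma}\label{lem:strong}
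No typical sequence has a strong chain in which the intervals $I_0,\dots,I_{n-1}$ of each arc have disjoint interiors.
\end{lemma}

In applying the lemma we need not check that the total length is $o(1)$. This can be arranged by shrinking the intervals slowly towards the marked points.

\begin{proof}
Let $K$ be large in terms of $d$, and set $A:=30dK^2$, $\gamma:=\frac12A^{-d(d+1)}$ and $L:=\gamma/(9K)$. Consider one arc, and say that $x_0$ is the right endpoint. Let $h_j(u)$ be the $j$th iterate of $x_0+u\abs{I_0}$ and let $r_j:=\abs{I_j}$. Then $h_j'=(1+o(1))r_j$ on $[-1,1]$. A time $0\leq j<n$ is a \emph{node} of \emph{level} $\ell_j\in[0,L]$ if $h_j(\ell_j)$ is a cut. By disjointness,
\begin{equation}\label{eq:lac}
\text{two nodes $j\neq k$ at the same cut have $r_j\leq2Lr_k$ or $r_k\leq2Lr_j$.}
\end{equation}

A \emph{flight} follows an interval along consecutive letters of the chain, within the sets $h_j([-L,L])$, so that every intermediate image $V$ is at distance at least $K\abs V$ from the cuts. A \emph{ball} is an interval $B(c_i,\varrho)$ from which a flight starts at a node. It \emph{captures} the subsets of $B(c_i,\varrho/K)$. We say that $V$ \emph{leads to} $V'$ if there is a succession of flights, the first starting from $V$ and the last ending inside $V'$, in which the end of each flight is captured by the ball that starts the next. A \emph{circuit} is a ball which leads to a set that it captures.

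\emph{Step 1: there is no circuit.} Given a circuit, keep only the largest of its balls $B(c_i,\varrho_i)$ at each cut. The flight of each of these is still captured by one of them. Suppose that the flight from $c_i$ begins with the letter $i$, the other case being symmetric. We want to move $c_i$ to a point $c_i'\in[c_i+\varrho_i/2,c_i+\varrho_i]$ which lies in no intermediate image of these flights.

The images which meet this range have length at most $\varrho_i/K$. They belong to $O(d^2)$ portions of arcs, and along each portion $\abs V/r_j$ is almost constant and at most $3L$. In one portion, those with $r_j\leq\varrho_i$ have total length $O(L\varrho_i)$, by disjointness. For the same reason only boundedly many have $r_j\in[s,2s]$ when $s\geq\varrho_i$. So the remaining ones have total length $O(\varrho_i/K)$. Thus half of the range is available and the moves can be made.

Now $U_i:=[c_i-\varrho_i,c_i']$ follows its flight admissibly, until the flight ends or an image falls between some $c_j$ and $c_j'$. In either case it lands in some $U_j$ and has length at most $2\varrho_j/K$. A cycle of such transitions gives a sink through some $U_i$. After one least period the image of $U_i$ meets $U_i$, and so has length at most $2\varrho_i/K$. Thus the multiplier is less than $\frac12$, contrary to Lemma~\ref{lem:nosink}.

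\emph{Step 2: crossing an arc.} Add a time $-1$, with $h_{-1}=h_0$ and no letter. We prove the following by induction on $t-s$.

\emph{Claim.} Let $-1\leq s<t\leq n$, $a\geq0$ and $a+2\lambda\leq L$. Suppose that all nodes in $(s,t)$ have level at least $a$. Write $W(j,\lambda):=h_j([a-\lambda,a+\lambda])$. Then $W(s,\gamma\lambda)$ leads to $W(t,\lambda)$.

Let $j<k$ be nodes in $(s,t)$ at the same cut, with levels at most $a+\lambda/2$, such that no node between them has level less than $\ell_j$. Then
\begin{equation}\label{eq:ascend}
r_k\geq2r_j.
\end{equation}
Otherwise $r_k\leq2Lr_j$. By the inductive hypothesis for $(j,k,\ell_j,\lambda/2)$, the ball of radius $\gamma\lambda r_j/3$ would lead to a set within $3L\lambda r_j$ of the cut. That is a circuit.

Next we describe a \emph{backward step} from $W(k,\lambda')$, where $s<k\leq t$ and $\lambda'\leq\lambda/2$. List the nodes $j_1<j_2<\cdots$ in $(s,k)$ whose level does not exceed that of any later node in $(s,k)$. Their levels increase. Choose $\beta\in\{\lambda'A^{-1},\dots,\lambda'A^{-d}\}$ so that no cut has its first listed node at a level in $(a+\beta/A,a+\beta]$. Keep the listed nodes of level at most $a+\beta$, and add $j_0:=s$ with level $a$. Let $g_i$ be the distance from the level of $j_i$ to the next level, or to $a+\beta$ for the last. Let $\nu_i$ be the number of earlier listed nodes at the same cut as $j_i$, with $\nu_0=0$.

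Since $\sum g_i=\beta$ and $\sum2^{-\nu_i}<2d$, some $g_i$ is at least $2^{-\nu_i}\beta/(2d)$. Take the interval of radius $g_i/(4K)$ about the level of $j_i$. Its image under $h_{j_i}$ has a flight into $W(k,\lambda')$. If $i=0$ this says that $W(s,\beta/A)$ leads to $W(k,\lambda')$. Otherwise let $j$ be the first listed node at the cut of $j_i$, and put $\lambda_j:=\beta/A$. Then $\ell_j\leq a+\lambda_j$, and $r_{j_i}\geq2^{\nu_i}r_j$ by \eqref{eq:ascend}. Hence the ball of radius $3K\lambda_jr_j$ at this cut leads to $W(k,\lambda')$ and captures $W(j,\lambda_j)$.

Call $k$ \emph{good} if $k=t$, or if $W(k,\lambda/2)$ is captured by a ball which leads to $W(t,\lambda)$. Start from $W(k,\lambda/2)$, with $k>s$ the earliest good time, and make up to $d$ successive backward steps. All the radii $\beta/A$ lie between $\gamma\lambda$ and $\lambda/2$. If we reach $s$ the Claim is proved. If not, we obtain nodes $j'<j<k$ at the same cut, and we use \eqref{eq:lac}. If $r_j\leq2Lr_{j'}$, the ball found for $j'$ captures $W(j,\lambda_j)$, which is a circuit. If $r_{j'}\leq2Lr_j$, the ball found for $j$ captures $W(j',\lambda/2)$, so $j'$ is good. Both are impossible, and the Claim follows.

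\emph{Step 3.} Apply the Claim to each whole arc, with $s=-1$, $a=0$ and $\lambda=L/2$. By \eqref{eq:strong} the last interval for one arc lies inside the first interval for the next. If any ball is used we obtain a circuit. If none is used, an interval is mapped admissibly into itself with derivative $o(1)$, which gives a sink. Its multiplier over the least period does not tend to $1$, for then some arc would contain many periods and its intervals would overlap. This contradicts Lemma~\ref{lem:nosink}.
\end{proof}

\begin{lemma}\label{lem:neutral}
Some typical sequence has a chain of one arc, along a primitive word $w$, such that $f_w$ rescaled on $I_0$ tends to the identity.
\end{lemma}

\begin{proof}
It suffices to find a chain of one arc with $\abs{I_n}\asymp\abs{I_0}$. Indeed, if its word is $v^k$ then $f_v(x)$ lies between $x$ and $f_v^k(x)$, so we may take the word to be primitive. The limit map is affine and sends $[-1,1]$ into itself. By Lemma~\ref{lem:nosink} it is the identity.

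Take the chain of Lemma~\ref{lem:chain}. If $\abs{I_n}\asymp\abs{I_0'}$ for two distinct consecutive arcs, we join them after trimming a proportion $o(1)$ from $I_0$. So either we are done or $\abs{I_n}=o(\abs{I_0'})$ for every arc. In the latter case mark the point of $I_0'$ nearest to $I_n$ and keep the larger side. This gives a strong chain. Choose $\ve\to0$ so that the left side of \eqref{eq:strong} is at most $\ve\abs{I_0'}$, and end each arc at the first positive time for which this inequality holds.

Let $\hat I_j$ be the iterates of the part of $I_0$ of relative length $\sqrt\ve$ next to $x_0$. These also form a strong chain. Consider the pairs $k<l<n$ in a common arc for which the interiors of $\hat I_k$ and $\hat I_l$ meet. Let $\Lambda$ be the limit of the largest ratio $\abs{I_l}/\abs{I_k}$ among them, with $\Lambda=0$ if there are none. For each such pair $\abs{x_k-x_l}=o(\abs{I_k}+\abs{I_l})$.

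If $\Lambda=0$, no $\hat I_l$ lies in the interior of an earlier $\hat I_k$, by Lemma~\ref{lem:nosink}. So trimming a proportion $o(1)$ at both ends makes the intervals disjoint, contrary to Lemma~\ref{lem:strong}. Suppose $\Lambda>1$. Overlapping admissible intervals have the same letter, so we can push the pair forward until $l=n$. Then $\abs{x_k-x_0'}+\abs{I_k}<\abs{x_n-x_0'}+\abs{I_n}$, contrary to the choice of $n$. Hence $0<\Lambda\leq1$, and $I_k,\dots,I_l$ is the required arc.
\end{proof}

\section{Reduction to Circle Maps}\label{sec:circles}

\begin{lemma}\label{lem:cells}
There are a typical sequence, a primitive word $w$, an interval $Z$ whose iterates $Z_0,\dots,Z_{n-1}$ (the \emph{cells}) have disjoint interiors, a nonempty set $T\subset S$ and $\theta>0$ such that:
\begin{enumerate}
\item $f_w$, rescaled on $Z$, tends to the identity in $\cC^2$ on $(1+\theta)Z$;
\item for $i\in T$ there are cells $Z_i^-$ and $Z_i^+$ of comparable length, with letters $i$ and $i+1$, whose right and left endpoints respectively are within $o(\abs{Z_i^\pm})$ of $c_i$;
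\item the iterates of $(1+\theta)Z$ are admissible, except at these ends of these cells.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the arc of Lemma~\ref{lem:neutral}. Then $n\to\infty$, since $X$ contains no neutral periodic orbit. All but a proportion $o(1)$ of $I_0$ follows $w$ admissibly twice. The first $n$ iterates of this part are disjoint, because $w$ is primitive. Enlarge it concentrically until two iterates first touch, and call the result $Z$.

The cells have length $o(1)$. If not, stop enlarging when one of them has a fixed small length. If this cell is a bounded number of steps from the end, then $Z_0$ also has definite length. So in the limit we obtain an infinite string of intervals with disjoint interiors, the first of which has a point of $X$ in its interior. But such a string accumulates at every point of $X$.

If a cut lies inside a cell, move it within the cell to a relative distance $o(1)$ from the end prescribed by the letter. The cells are now admissible up to a proportion $o(1)$, and Lemma~\ref{lem:nosink} gives (1). Moreover,
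\begin{equation}\label{eq:comp}
\text{two cells at distance $o(1)$ times the larger length have comparable lengths.}
\end{equation}
Otherwise, going cyclically from the larger to the smaller, we would contradict Lemma~\ref{lem:strong}.

Let $T$ be the set of cuts which satisfy (2). Push the two touching cells forward cyclically. They remain adjacent, up to relative error $o(1)$, until their letters differ. This happens within $n$ steps, so $T$ is not empty. By \eqref{eq:comp} at most one cell on each side of a cut is at relative distance $o(1)$ from it. If a cut outside $T$ has such a cell, then \eqref{eq:comp} gives a definite free space on its other side. We move the cut into this space, and (3) follows.
\end{proof}

Give each enlarged cell the coordinate $y\in[-1-\theta,1+\theta]$ transported from $Z$. The \emph{level} of a point near $c_i$, $i\in T$, is its coordinate in $Z_i^-$. Let $\psi_i$ be the limit of the change of coordinate from $Z_i^-$ to $Z_i^+$. This is a M\"obius map with $\psi_i(1)=-1$. Let $\alpha^\pm(i)$ be the index of the next cell $Z^\pm_j$ after $Z_i^\pm$ in cyclic time order. Both $\alpha^-$ and $\alpha^+$ are cyclic permutations of $T$.

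Consider a point at $i$ with level $y$ near $1$. If it is left of the cut, it next comes near a cut at $\alpha^-(i)$, with level $y+o(1)$. If it is right of the cut, it does so at $j=\alpha^+(i)$, with level $\psi_j^{-1}\psi_i(y)+o(1)$.

\begin{lemma}\label{lem:holonomy}
All the $\psi_i$ are equal.
\end{lemma}

\begin{proof}
Go from $i$ to $j=\alpha^+(i)$ and then apply $\alpha^-$ until $i$ is reached. This path passes each cut at most once. So its word is primitive, and small definite moves of the cuts make it admissible near level $1$. The limit return map is $\psi_j^{-1}\psi_i$. By Lemma~\ref{lem:nosink} its multiplier at $1$ is at least $1$. The product of these multipliers over $i$ is $1$. So each equals $1$, and the same lemma shows that each map is the identity.
\end{proof}

Thus all edges $i\to\alpha^\pm(i)$ preserve the level, up to an error $o(1)$ in $\cC^2$. Each simple cycle of edges has a return map $g$, and we call $g-\mathrm{id}$ its \emph{drift}. We now increase $\tau$ as in Lemma~\ref{lem:dist}, with $t\to0$ so slowly that these errors are $o(t)$. Each drift becomes $t(v+o(1))$, where the function $v$ is either positive or identically zero. For the cycles $\alpha^-$ and $\alpha^+$, which both spell $w$, it is positive along the whole cell.

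By considering the limits of the zero sets, choose a short interval of levels near $1$ on which each drift either has no zero or has $o(1)$-dense zeros. Move the cuts in $T$ so that their levels converge to distinct interior points $u_i$ of this interval.

Now follow a generic orbit of the measure $\mu$ of the present parameter. It approaches each $c_i$, $i\in T$, infinitely often. At level $y$ it uses $\alpha^-$ at $i$ if $y<u_i$, and $\alpha^+$ otherwise. So it falls onto a cycle and drifts along it, until it \emph{crosses} a cut belonging to that cycle. It then falls onto a new cycle, determined by this cut and the direction of crossing. A cycle with no cut ahead of it must be $\alpha^+$. In that case the orbit drifts across the cells from $y\approx-1$ to $y\approx1$ and arrives on the cycle $\alpha^-$.

If a cycle met in this way had dense zeros, or passed through the cut just crossed with drift pointing back to it, the orbit would stay near one level for ever. This is impossible if $\abs T\geq2$, and it does not arise if $\abs T=1$. For the same reason no cut is crossed in both directions. Hence the crossings are eventually periodic, and a period $i_1,\dots,i_m$ contains each element of $T$ once. We let $i_1$ be the cut of lowest level. It is crossed upwards, from the cycle $\alpha^-$.

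Let $g_k$ be the return map at $i_k$ of the cycle before the $k$th crossing. Orbits which cross land in the interval $U_k$ between $c_{i_k}$ and $g_k(c_{i_k})$. Rescale $U_k$ to unit length and join its ends, so that it is a circle with the cut at a point $0_k$. The passage from one crossing to the next is a map
\[
G_k=g_{k+1}^N\circ e_k:U_k\to U_{k+1},
\]
where $e_k$ is the path from $i_k$ to $i_{k+1}$, and $N\to\infty$ depends on the point. It lifts to a map of $\bR$ which commutes with integer translations. The lift is continuous and increasing, except for a jump $\ve_k$ at $0_k$. A positive jump leaves a gap in the image.

The variation of $\log g_{k+1}'$ is $o(1)$ and its fundamental domains are disjoint. So $(g_{k+1}^N)'$ is $1+o(1)$ times the ratio of the drifts at the final and initial points. It follows that $G_k'$ converges uniformly to a constant $b_k\in[0,\infty]$. This is the limit of the absolute ratio of the drifts before and after the $k$th crossing. The measure $\mu$ induces non-atomic probability measures $\nu_k$ on the circles, with $(G_k)_*\nu_k=\nu_{k+1}$. They are ergodic for the composition, and
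\begin{equation}\label{eq:nu}
\sum_k\int\log G_k'\,d\nu_k\leq0,\qquad 0_k\in\operatorname{supp}\nu_k.
\end{equation}
This description remains valid after the small further moves made below.

\begin{lemma}\label{lem:slopes}
Every $b_k$ equals $1$. If $m=1$ then $\ve_1\leq0$.
\end{lemma}

\begin{proof}
Suppose $m=1$ and $\ve_1>0$. Then the lift is increasing and has irrational rotation number. The iterates of the gap $\Gamma$ are disjoint and have $\nu_1$-measure zero, so they avoid $0_1$. They accumulate on the support of $\nu_1$, which contains an endpoint of $\Gamma$. The $F$-iterates of $\Gamma$ are therefore admissible. They are also disjoint, since their itinerary is not eventually periodic. This contradicts Lemma~\ref{lem:strong}.

Suppose $m\geq2$ and $b_k<1$. Then the image of $G_k$ misses a definite part of $U_{k+1}$. Move $c_{i_{k+1}}$ into this part. The new cut is not in the support of the new $\mu$, contrary to the definition of $E$. So all $b_k\geq1$, and \eqref{eq:nu} gives equality.
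\end{proof}

Consequently $\ve_k=o(1)$, the variation of $\log G_k'$ is $o(1)$, and all $m$ cycles have $v>0$. Each of the $N$ factors of $g_{k+1}^N$ contributes $(1+o(1))/t$ to $\partial_tG_k$, while $e_k$ and the rescalings contribute $O(1/t)$. So there are numbers $\sigma_k\asymp t^{-2}$, with sum $\sigma$, such that
\begin{equation}\label{eq:dt}
\partial_tG_k=\sigma_k+o(\sigma),\qquad\partial_t\ve_k=o(\sigma),
\end{equation}
uniformly, for changes of $t$ of size at most $1/\sigma$.

\section{Circle Maps with Small Jumps}\label{sec:jumps}

If all the jumps vanish then $U_1$ is a rotation interval and $\mu$ is rotational. This is excluded by the definition of $E$. We now pass to the scale at which the jumps become visible, and obtain a contradiction there.

Write $G$ for the map formed by the $G_k$ on the union of the circles. Fix a large $K$. Let $\hat G$ be the homeomorphism obtained by spreading each jump linearly over $N_k:=B(0_k,K\abs{\ve_k})$. The variation of $\log\hat G'$ is $O(1/K)$, and $\hat G$ also satisfies \eqref{eq:dt}. Let $p_s/q_s$ be the convergents of the rotation number $\rho$ of $\hat G^m$. On the lifts put
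\[
H_s:=G^{mq_s}-p_s,\qquad\hat H_s:=\hat G^{mq_s}-p_s,\qquad\ell_s(x):=\abs{\hat H_s(x)-x},
\]
with $q_{-1}=0$ and $p_{-1}=1$. We use Denjoy's estimates in the following form, with constants independent of $K$. We have $\abs{\hat H_s'-1}\leq\frac1{10}$ and $\ell_s=O(\ell_{s-1})$. The points $\hat G^jx$, $0\leq j<mq_{s+1}$, divide each circle into arcs of length comparable to the local value of $\ell_s$. For these $j$ (or for $j\leq mq_s$, if $\rho=p_s/q_s$),
\begin{equation}\label{eq:denjoy}
\ell_s(\hat G^jx)\asymp(\hat G^j)'(x)\,\ell_s(x).
\end{equation}
Call $s$ \emph{wide} if $\ell_s(0_k)\geq K^2\abs{\ve_k}$ for every $k$. Call it \emph{critical} if in addition $\abs{\ve_k}/\ell_s(0_k)$ is definite for some $k$. Note that $s=-1$ is wide.

\begin{lemma}\label{lem:flux}
If $s$ is wide then $\rho\neq p_s/q_s$. If $s$ is critical then $\ve_k/\ell_s(0_k)$ is positive and definite for some $k$.
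\end{lemma}

\begin{proof}
Let $\varphi:=H_s-\mathrm{id}$. The maps $G$ and $\hat G$ differ only on the $N_k$, and there by $O(\ell_s/K^2)$. In $mq_s$ steps an orbit of $\hat G$ comes near each $N_k$ at most once. By \eqref{eq:denjoy} and induction along the orbit,
\[
\varphi=(1+O(1/K))(\hat H_s-\mathrm{id}).
\]
Since $G$ and $H_s$ commute, $\varphi(Gx)=G(x+\varphi(x))-G(x)$. If $0_k$ lies between $x$ and $H_sx$ then $\abs{\varphi(x)}\asymp\ell_s(0_k)$, which is much larger than the jump. So the sign of $\varphi$ is invariant. It is therefore almost everywhere constant, and it is not zero because the measures are non-atomic. Say that $\varphi>0$.

Lift $\nu_k$ to $\bR$ and let $\Theta$ be the measure of $\{x:x<z\leq H_sx\}$. By invariance this does not depend on $z$. So $\Theta=\int\varphi\,d\nu_k>0$, which is a rotation number and does not depend on $k$. If $\hat H_s$ fixed a point $z$ we would have $\abs{\varphi(x)}\leq\frac12\abs{x-z}$, and then $\Theta=0$. This proves the first statement.

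On the $k$th circle,
\[
\log\frac{\varphi(Gx)}{\varphi(x)}=\log G'(x)+O\Big(\operatorname*{Var}_{[x,H_sx]}\log G'\Big)+\mathbf 1_{\{x<0_k\leq H_sx\}}\log\Big(1+\frac{(1+o(1))\ve_k}{\varphi(x)}\Big).
\]
Integrate and sum over $k$. The left side is a bounded coboundary and gives zero. The first term on the right is non-positive by \eqref{eq:nu}, and the second gives $o(\Theta)$ by Fubini's theorem. The last term gives a quantity comparable to $\Theta\ve_k/\ell_s(0_k)$ for each $k$. These quantities therefore sum to at least $-o(\Theta)$, and the second statement follows.
\end{proof}

\begin{lemma}\label{lem:critical}
After a move of $\tau$ there is a critical $s$.
\end{lemma}

\begin{proof}
There is a first $s$ which is not wide. This follows from Lemma~\ref{lem:flux} if $\rho$ is rational, and from Denjoy's theorem otherwise. Put
\[
e_k:=\frac{\abs{\ve_k}}{\ell_{s-1}(0_k)},\qquad a_k:=\frac{\hat H_s(0_k)-0_k}{\ell_{s-1}(0_k)}.
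\]
If $s-1$ is not critical then all $e_k\to0$. Let $e$ be the largest $e_k$ among the indices with $a_k=O(e_k)$. Since $s$ is not wide, $e>0$.

Increase $t$ by $\Delta/\Sigma$, where $\Sigma:=\sigma\sum_{j<mq_s}1/\ell_{s-1}(\hat G^jx)$. Up to a bounded factor $\Sigma$ is independent of $x$, because any two such orbit segments interlace with bounded multiplicity. For $\Delta=o(1)$ the orbit segments move by a small fraction of their spacing. By \eqref{eq:dt} and \eqref{eq:denjoy}, keeping the denominators fixed, we have $\partial_\Delta a_k\asymp1$ while $e_k$ changes by $o(\Delta)$.

Let $\Delta$ range over $[0,Me]$, with $M$ a large constant. For an index with $e_k=O(e)$, the inequality $\abs{a_k}\geq K^2e_k$ fails only on a set of length $O(e)$, independently of $M$. For any other index $\abs{a_k}\gg e_k\gg e$ throughout. So we can move $\tau$ to make the inequality hold for every $k$. For the index which defines $e$ we still have $a_k=O(e_k)=o(1)$. The latter gives $\abs{q_s\rho-p_s}=o(1/q_s)$, so $p_s/q_s$ is a convergent of the new rotation number. It is critical.
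\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Take a critical $s$, and $k$ as in Lemma~\ref{lem:flux}. By Lemma~\ref{lem:slopes}, $m\geq2$. Let $\Gamma_1$ be the gap in the image of $G_k$ and let $\Gamma_j:=\hat G^{j-1}\Gamma_1$. For $1\leq j<mq_{s+1}$ the interval $\Gamma_j$ contains $y_j:=\hat G^j(0_k)$. Its length, divided by $\ell_s(y_j)$, is definite and is $O(K^{-2})$.

Each $0_l$ with $l\neq k$ has a nearest point $y_j$ on either side. Choose $j$ and $l$ so that $y_j$ is the earliest of all these neighbours. Move the cut $c_{i_l}$ into the middle half of $\Gamma_j$.

The new map differs from $\hat G$ only on the intervals $N_1,\dots,N_m$ and between the old and new positions of the cut. There it differs by $O(\ell_s/K^2)$. By the choice of $j$, the intervals $\Gamma_1,\dots,\Gamma_{j-1}$ are at distance at least a constant times $\ell_s$ from these sets. So, for the new map, the full preimage of $\Gamma_{i+1}$ is $\Gamma_i$ for $i<j$, and $\Gamma_1$ has no preimage. Hence $\Gamma_j$ has zero mass for every invariant measure. It contains the new cut in its interior, which contradicts \eqref{eq:nu}.
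\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Take a parameter which satisfies Proposition~\ref{prop:key} and Lemma~\ref{lem:generic}. In the compact space of all orbits $(x_j,w_j)$, consider those which converge to a given sink, or which enter the interior of a rotation interval of a given rotational measure. These sets are open, and each has positive mass for exactly one ergodic measure. Let $\mathcal K$ be the complement of their union. It is compact and forward invariant, and each of its ergodic measures has $\chi>0$. By compactness some iterate has derivative at least $3$ on all of $\mathcal K$. This proves (2). If there were infinitely many sinks and rotational measures, they would accumulate on a measure carried by $\mathcal K$ with $\chi\leq0$. This proves (1).

Let $Y$ be the set of points described in (2). It lies in a finite union $V$ of intervals on which $F^N$ is smooth with derivative at least $\frac52$. Define a map $\tilde F$ of $[0,2]$ which equals $F^N$ on $V$, and elsewhere is piecewise affine with slope $3$ and values in $(1,2]$. This is a piecewise $\cC^2$ expanding map with finitely many branches. By \cite{LY,LiY,HK} it has finitely many ergodic absolutely continuous invariant measures, and their basins cover almost every point. Their densities have bounded variation and they are exponentially mixing up to a period.

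The $\tilde F$-orbit of a point of $Y$ is its $F^N$-orbit. So any of these measures whose basin meets $Y$ is carried by $[0,1]$, hence by $V$, and is $F^N$-invariant. Averaging its first $N$ images under $F$ gives (3). \qed

\begin{proof}[Proof of Corollary~\ref{cor:prev}]
For each branch and each rational interval take a smooth bump function which is positive exactly on that interval. Add these to the branches with independent coefficients, uniformly distributed in intervals so small that the series converges in $\cC^\infty$. Together with Lebesgue measure on a cube of changes of $\tau$ and of the cuts, this gives a compactly supported measure on perturbations. Fix any initial map. By Fubini's theorem the conclusions of the Main Theorem and Lemma~\ref{lem:generic} hold for almost every perturbation which stays in our class.

Suppose that such a map has a rotation interval at $c_i$. Continuity at its joined ends gives $f_u(c_i)=f_v(c_i)$, where $u$ begins with $i$ and $v$ with $i+1$. Neither orbit returns to $c_i$. So the coefficient of a bump for $f_i$, supported close enough to $c_i$, changes the left side with positive derivative and leaves the right side fixed. For given $u$, $v$ and bump this is an event of measure zero, and there are countably many choices.
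\end{proof}

\end{document}
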